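\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cusp forms in products of automorphic representations]{Cusp forms in products of automorphic representations of general linear groups, and the dimension equation}
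\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\pi_1,\dots,\pi_l$, $l\geq 2$, be irreducible automorphic representations of $\GL_n(\BA)$, none of them one-dimensional. We prove that their product has a nontrivial cuspidal projection if and only if the ranks of the nilpotent orbits attached to the $\pi_i$ add up to at least $n$. We deduce Ginzburg's conjecture that a Rankin--Selberg integral on $\GL_n$ with four or more factors, which satisfies the dimension equation, is zero. We also list the orbits which occur in the nonzero integrals with three factors satisfying this equation.
\end{abstract}

\section{Introduction}

Let $F$ be a number field with ring of adeles $\BA$, and let $G=\GL_n$, $n\geq 2$, with center $Z$. By an automorphic representation we mean an irreducible submodule of the space of automorphic forms. Let $\pi_0$ be a cuspidal representation of $G(\BA)$, and let $\pi_1,\dots,\pi_l$, $l\geq 2$, be automorphic representations which are not one-dimensional. When the product of the central characters is trivial, we can form
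\begin{equation}\label{1.1}
\int_{Z(\BA)G(F)\backslash G(\BA)}\varphi_0(g)\varphi_1(g)\cdots\varphi_l(g)\,dg,\qquad \varphi_i\in\pi_i.
\end{equation}
The number $l+1$ is called the length of the integral. The Rankin--Selberg integral for $\GL_n\times\GL_n$ is an example of length three.

The Fourier coefficients of an automorphic representation $\pi$ are supported on a unique maximal nilpotent orbit $\CO(\pi)$ (see Prop.\ \ref{prop 2.3}), which we identify with a partition of $n$. Denote by $\rk(\pi)$ the rank of a matrix in this orbit, that is, $n$ minus the number of parts. Our main theorem is the following.

\begin{thm}\label{thm A}
For $\pi_1,\dots,\pi_l$ as above, the following are equivalent.
\begin{enumerate}
\item There is a cuspidal representation $\pi_0$ for which \eqref{1.1} is not identically zero.
\item There are $\varphi_i\in\pi_i$ such that $\varphi_1\cdots\varphi_l$ is a nonzero cuspidal function.
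\item $\rk(\pi_1)+\cdots+\rk(\pi_l)\geq n$.
\end{enumerate}
\end{thm}

Condition (3) appears in another context. It is one of the two conditions in Simpson's solution \cite{Si92} of the Deligne--Simpson problem on products of matrices, when one of the conjugacy classes has distinct eigenvalues. Here the cusp form plays the role of that class. For a related connection between this problem and tensor products of characters of $\GL_n(\BF_q)$, see \cite{Le13}.

Our motivation is the dimension equation. Put $\dim\pi=\frac12\dim\CO(\pi)$. Ginzburg observed that the known Eulerian integrals of the form \eqref{1.1} satisfy
\begin{equation}\label{1.2}
\dim\pi_0+\dim\pi_1+\cdots+\dim\pi_l=n^2-1,
\end{equation}
and he proposed to classify global integrals by means of such equations. See \cite{G14}, \cite{G16a}, \cite{FG21}. Equation \eqref{1.2} has solutions of length greater than three. For example, take a cusp form and three mirabolic Eisenstein series on $\GL_4$. Ginzburg conjectured that every integral \eqref{1.1} of length at least four, which contains an Eisenstein series and satisfies \eqref{1.2}, is identically zero. The conjecture is stated in this form in \cite{G16b}, and it is proved there for certain families of Speh representations and Eisenstein series. To our knowledge, the general case has remained open. We prove it, with no restriction on the representations.

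\begin{thm}\label{thm B}
Assume that $l\geq 3$ and that \eqref{1.1} is not identically zero. Then
$$
\dim\pi_0+\dim\pi_1+\cdots+\dim\pi_l\geq n^2.
$$
In particular, an integral of length at least four which satisfies \eqref{1.2} is zero.
\end{thm}

For length three, we obtain a complete list of orbits.

\begin{thm}\label{thm C}
Assume that $l=2$ and that \eqref{1.1} is not identically zero. Then $\dim\pi_0+\dim\pi_1+\dim\pi_2\geq n^2-1$, unless $n=2k\geq4$ and $\CO(\pi_1)=\CO(\pi_2)=(2^k)$. Equality holds exactly when $\{\CO(\pi_1),\CO(\pi_2)\}$ is one of the following pairs, where $k\geq2$:
\begin{enumerate}
\item $(2,1^{n-2})$ and $(n)$;
\item $(2^k)$ and $(3,2^{k-2},1)$, with $n=2k$;
\item $(2^k,1)$ and $(3,2^{k-1})$, with $n=2k+1$;
\item $(2^2,1^2)$ and $(3^2)$, with $n=6$.
\end{enumerate}
Conversely, if the orbits of $\pi_1,\pi_2$ form one of these pairs, then \eqref{1.1} is nonzero for some $\pi_0$.
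\end{thm}

These four cases are Simpson's hypergeometric, even, odd and extra families of rigid local systems. A partial classification of the integrals of length three was given in \cite{G16a}. The unramified factors of an Eulerian integral involving a Speh representation with orbit $(2^k)$ were recently computed by Loh \cite{Lo26}. Ginzburg also formulated his conjecture for integrals in which the $\varphi_i$ are replaced by Fourier coefficients of forms on larger groups. We do not treat that version.

The method comes from the paper \cite{GS24} of Ginzburg and Soudry. They regard the global Bernstein--Zelevinsky derivative as a descent from one general linear group to a smaller one. The vanishing of the coefficients of higher orbits controls each step, and they apply this inductively to find the poles of Eisenstein series induced from Speh representations. We use such a descent twice.

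In Sec.\ 2, we descend a single representation. Together with an argument of Kazhdan and Patterson \cite{KP84}, this identifies $\CO(\pi)$ with the orbit of an unramified component. In Sec.\ 3, we combine this with Franke's filtration to express the elements of $\pi$ through Eisenstein series whose inducing data contain a Speh representation of length at least $n-\rk(\pi)$. When $\rk(\pi)<\frac n2$, this Speh representation is a character. This step is in the spirit of the results of Howe \cite{Ho81} and Li \cite{Li97} on forms of low rank.

If (3) fails, all the $\pi_i$ but one have rank less than $\frac n2$, and \eqref{1.1} unfolds to periods of the product of the cusp form with the remaining factor. In Sec.\ 4, we descend this product, removing a block of coordinates at each step. Every branch of the descent ends either in a constant term of the cusp form, or in a coefficient of the other factor whose rank is too large. The vanishing follows in Sec.\ 5. In Sec.\ 6, we prove that (3) implies (2), by factoring the affine generic character of Gross and Reeder \cite{GR10} into $l$ degenerate characters. Theorems \ref{thm B} and \ref{thm C} are deduced in Sec.\ 7.

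\vspace{0.4cm}
\noindent{\bf Some notation.} We fix a nontrivial character $\psi$ of $F\backslash\BA$, and write $[H]=H(F)\backslash H(\BA)$. Partitions are ordered by dominance, and $\lambda^t$ is the transpose of $\lambda$. For a finite place $v$, $\BA^v$ denotes the adeles away from $v$. We embed $\GL_m$ in the upper left corner of $G$, and $P_m\subset\GL_m$ is the subgroup of matrices with last row $(0,\dots,0,1)$. Normalized parabolic induction is denoted by $\times$. We write $G(\BA)=A\times G(\BA)^1$, where $A$ is the group of positive real scalars. Up to a constant, \eqref{1.1} is the integral over $G(F)\backslash G(\BA)^1$. After twisting by powers of $|\det|$, we may therefore assume that all the $\pi_i$ are trivial on $A$.

Matrices act on column vectors. For a subspace $W\subset F^n$, let
$$
S_W=\{g\in\SL_n:\ (g-1)F^n\subset W\}\cong\SL(W)\ltimes\Hom(F^n/W,W).
$$
Note that $S_{W'}\subset S_W$ when $W'\subset W$.

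\section{The nilpotent orbit of an automorphic representation}

In this section, we compute $\CO(\pi)$ from one unramified component of $\pi$. For the discrete spectrum and for isobaric sums of Speh representations, the orbit was determined in \cite{G06}, \cite{JL13}, \cite{LX21}.

\subsection{Whittaker pairs} Let $h$ be a one parameter subgroup of $G$, and let $X\in M_n(F)$ satisfy $h(t)Xh(t)^{-1}=t^{-2}X$. We use only pairs $(h,X)$ for which either $h$ is neutral, that is, comes from an $sl_2$-triple containing $X$, or all the weights of $h$ on $M_n$ are even. Let $N_h$ be the unipotent group whose Lie algebra is the sum of the spaces of weight at least $2$. Put $\psi_X(u)=\psi(\tr(X(u-1)))$, and
$$
\CF_{h,X}(\varphi)(g)=\int_{[N_h]}\varphi(ug)\psi_X^{-1}(u)\,du.
$$
The set $\CO(\pi)$ consists of the maximal orbits of elements $X$ for which the coefficient with neutral $h$ is nonzero on $\pi$. We need the following case of \cite{GGS17}, Theorem C.

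\begin{thm}\label{thm 2.1}
If $\CF_{h,X}$ is nonzero on $\pi$, then so is $\CF_{h',X}$, for $h'$ neutral for $X$.
\end{thm}

\subsection{Segments} Let $v$ be a finite place. A segment of length $b$ is a set $\Delta=\{\chi,\chi|\cdot|,\dots,\chi|\cdot|^{b-1}\}$ of characters of $F_v^*$. Let $\langle\Delta\rangle$ be the corresponding character of $\GL_b(F_v)$. Two segments are linked if their union is a segment different from both. In that case, the one which begins first is said to precede the other. For a multiset $\fm=\{\Delta_1,\dots,\Delta_t\}$, let $\lambda(\fm)$ be the transpose of the partition formed by the lengths, and let $d(\fm)$ be the largest length. Thus $d(\fm)$ is the number of parts of $\lambda(\fm)$. Put $\zeta=\langle\Delta_1\rangle\times\cdots\times\langle\Delta_t\rangle$. We recall the following facts.
\begin{enumerate}
\item[(a)] If $\Delta_i$ does not precede $\Delta_j$ whenever $i<j$, then $\zeta$ has a unique irreducible subrepresentation $\langle\fm\rangle$, which determines $\fm$ (\cite{Ze80}, Theorem 6.1).
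\item[(b)] Every irreducible subquotient of $\zeta$ has the form $\langle\fm'\rangle$, where $\fm'$ is obtained from $\fm$ by repeatedly replacing two linked segments by their union and intersection (\cite{Ze80}, Theorem 7.1). In particular, $d(\fm')\geq d(\fm)$.
\item[(c)] $\zeta$ is irreducible if no two segments are linked (\cite{Ze80}, Theorem 4.2). Every irreducible unramified representation is such a $\zeta$, with unramified characters.
\item[(d)] The highest derivative of $\langle\fm\rangle$ has order $t$. It is $\langle\fm^-\rangle$, where $\fm^-$ is obtained by removing the last element of each segment (\cite{Ze80}, Theorem 8.1).
\item[(e)] Every orbit which supports a generalized Whittaker functional on $\langle\fm\rangle$ is bounded by $\lambda(\fm)$ (\cite{MW87}, II.2).
\end{enumerate}

\subsection{The descent by global derivatives} For $1\leq j\leq n$, let $N_j$ be the unipotent radical of the standard parabolic subgroup of type $(n-j+1,1^{j-1})$, with the character $\psi_j(u)=\psi(\sum_{i=n-j+1}^{n-1}u_{i,i+1})$. Let $U_j$ be the unipotent radical of $P_{n-j+1}$, identified with the columns of size $n-j$. Then $N_{j+1}=U_jN_j$. As in \cite{GS24}, put
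$$
\CD_j^0\varphi(g)=\int_{[N_j]}\varphi(ug)\psi_j^{-1}(u)\,du,\qquad
\CD_j\varphi(g)=\int_{[U_j]}\CD_j^0\varphi(ug)\,du.
$$
For $j<n$, the Fourier expansion along $U_j$ reads
\begin{equation}\label{2.1}
\CD_j^0\varphi(g)=\CD_j\varphi(g)+\sum_{\gamma\in P_{n-j}(F)\backslash\GL_{n-j}(F)}\CD^0_{j+1}\varphi(\gamma g).
\end{equation}
The next lemma is the argument of \cite{KP84}, Theorem II.2.5.

\begin{lem}\label{lem 2.2}
Let $V$ be a space of smooth functions on $[G]$, stable under $G(F_v)$. Let $\varphi\in V$, and assume that $\CD^0_j\varphi$ vanishes on $P_{n-j+1}(F_v)G(\BA^v)$. Then the image of $\varphi$ in the twisted Jacquet module $V_{N_j(F_v),\psi_j}$ is zero.
\end{lem}

\begin{proof}
For $j=1$, we get $\varphi=0$, because $G(F)G(\BA^v)$ is dense in $G(\BA)$. Assume the lemma for $j$, and suppose that $\CD^0_{j+1}\varphi$ vanishes on $P_{n-j}(F_v)G(\BA^v)$. Let $K\subset\GL_{n-j}(F_v)$ be a compact open subgroup fixing $\varphi$, and let $e$ be the row $(0,\dots,0,1)$ of size $n-j$. Choose $f\in C_c^\infty(U_j(F_v))$ such that $\hat f(\xi)=\int f(u)\psi_v(\xi u)\,du$ is the characteristic function of $eK$. Put $\varphi'(g)=\int f(u)\varphi(gu)\,du$.

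Let $g=ag^v$, with $a\in\GL_{n-j}(F_v)$ and $g^v\in G(\BA^v)$. Then $\CD_j\varphi'(g)=\hat f(0)\CD_j\varphi(g)=0$, and
$$
\CD^0_{j+1}\varphi'(\gamma g)=\hat f(e\gamma a)\,\CD^0_{j+1}\varphi(\gamma g).
$$
If $\hat f(e\gamma a)\neq0$, then $\gamma a\in P_{n-j}(F_v)K$, and the second factor is zero. So all the terms of \eqref{2.1} vanish for $\varphi'$ at $g$. They also vanish at $ug$, for $u\in U_j(F_v)$, since each term transforms by a character. By induction, $\varphi'$ maps to zero in $V_{N_j(F_v),\psi_j}$, and hence in $V_{N_{j+1}(F_v),\psi_{j+1}}$. In the last module, $\varphi'$ and $\varphi$ have the same image, since $\hat f(e)=1$.
\end{proof}

\begin{prop}\label{prop 2.3}
Let $\pi$ be an automorphic representation, and let $\pi_v=\langle\fm\rangle$ be an unramified component. Then $\CO(\pi)$ consists of the single partition $\lambda(\fm)$. In particular, $\rk(\pi)=n-d(\fm)$.
\end{prop}

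\begin{proof}
A nonzero global coefficient gives a nonzero local functional. Hence, by (e), all the elements of $\CO(\pi)$ are bounded by $\lambda(\fm)$.

For the converse, let $V$ be any nonzero space of smooth functions on $[G]$ which is stable under $G(F_v)$ and is a sum of copies of $\langle\fm\rangle$. Write $\lambda(\fm)=(k_1,k_2,\dots)$. We show, by induction on $n$, that $V$ has a nonzero coefficient along the upper unipotent group, with respect to $\psi_X$, where $X$ is the direct sum of lower Jordan blocks of sizes $\dots,k_2,k_1$. The proposition then follows from Theorem \ref{thm 2.1}.

Put $k=k_1$. By (d), $V_{N_k(F_v),\psi_k}\neq0$. By Lemma \ref{lem 2.2}, $\CD_k^0$ is nonzero on $V$, and we are done if $k=n$. If $k<n$, then $V_{N_{k+1}(F_v),\psi_{k+1}}=0$ by (d), so that $\CD^0_{k+1}$ is zero on $V$. By \eqref{2.1}, $\CD_k=\CD_k^0$ on $V$. Choose $g^v\in G(\BA^v)$ such that $\CD_k\varphi(g^v)\neq0$ for some $\varphi\in V$. The functions $a\mapsto\CD_k\varphi(ag^v)$, $\varphi\in V$, form a nonzero space $V'$ of smooth functions on $[\GL_{n-k}]$. Up to a twist, $V'$ is a quotient of the $k$-th local derivative of $V$. By (d), it is a sum of copies of a twist of $\langle\fm^-\rangle$. Since $\lambda(\fm^-)=(k_2,k_3,\dots)$, the induction hypothesis applies to $V'$.
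\end{proof}

If $\rk(\pi)=0$, then $\pi_v$ is a character, and $\pi$ is one-dimensional by strong approximation. Thus, in Theorem \ref{thm A}, $1\leq\rk(\pi_i)\leq n-1$.

\section{Automorphic representations and Eisenstein series induced from Speh representations}

In this section, we show that a representation of given rank comes from Eisenstein series with a long Speh representation in their inducing data.

\subsection{Franke's filtration} By \cite{MW89}, the discrete representations of the standard Levi subgroups of $G(\BA)$ are the products of Speh representations
$$
\Pi=\Delta(\tau_1,m_1)\otimes\cdots\otimes\Delta(\tau_p,m_p),
$$
where $\tau_j$ is a unitary cuspidal representation of $\GL_{n_j}(\BA)$ and $\sum n_jm_j=n$. We take $\Pi$ trivial on the positive real center. For $s=(s_1,\dots,s_p)$, with $\sum n_jm_js_j=0$, put
$$
I(\Pi,s)=\Delta(\tau_1,m_1)|\cdot|^{s_1}\times\cdots\times\Delta(\tau_p,m_p)|\cdot|^{s_p},
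$$
and let $E(f,s)$ denote the corresponding Eisenstein series. Let $\CS$ be the algebra of differential operators in $s$ with constant coefficients. Then $I(\Pi,s)\otimes\CS$ is a module. It is filtered by the order of the operator, and the successive quotients are sums of copies of $I(\Pi,s)$. The main value of a meromorphic function at $s$ is the constant term of its Laurent expansion along a fixed generic line through $s$. The following is \cite{Fr98}, Theorem 14, together with the decomposition by cuspidal support in \cite{FS98}.

\begin{thm}\label{thm 3.1}
The space of automorphic forms trivial on $A$ is the direct sum of submodules $\CA_c$, indexed by the cuspidal supports $c$. Each $\CA_c$ has a finite filtration by submodules $\CA_c=\CA^0\supset\CA^1\supset\cdots\supset0$ with the following property. The quotient $\CA^i/\CA^{i+1}$ is a direct sum of modules of the form
\begin{equation}\label{3.1}
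(I(\Pi,s)\otimes\CS)_\Gamma,\qquad \Re(s_1)\geq\cdots\geq\Re(s_p),
\end{equation}
where $I(\Pi,s)$ has cuspidal support $c$, and the subscript denotes the coinvariants of a finite group of automorphisms. The class of $f\otimes\partial$ is represented in $\CA^i$ by the main value of $\partial E(f,\cdot)$ at $s$.
\end{thm}

\subsection{The spaces $\CE_m$} Consider the series $E(f,s)$ for which $\max_jm_j\geq m$. Let $\CE_m$ be the span of the Taylor coefficients of the functions $q(s)E(f,s)$ at arbitrary points, where $q$ is a polynomial which makes the product holomorphic near the given point. The main values of the derivatives of these series lie in $\CE_m$.

\begin{thm}\label{thm 3.2}
Let $\pi$ be an automorphic representation, trivial on $A$, and let $m=n-\rk(\pi)$. Then $\pi\subset\CE_m$.
\end{thm}

\begin{proof}
The projection of $\pi$ to $\CA_c$ is zero or isomorphic to $\pi$. So we fix $c$ and treat one such projection. Choose a finite place $v$ at which $\pi$ and $c$ are unramified. Call an element of a smooth $G(F_v)$-module \emph{small} if each irreducible subquotient of the module which it generates has the form $\langle\fm\rangle$, with $d(\fm)\geq m$. The small elements form a submodule, and homomorphisms preserve smallness. By Prop.\ \ref{prop 2.3}, the elements of $\pi$ are small. It suffices to prove that every small $\varphi\in\CA^i$ lies in $\CE_m$. We do this by descending induction on $i$.

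Let $(\Pi,s)$ be as in \eqref{3.1}. Write $\tau_{j,v}=\chi_{j,1}\times\cdots\times\chi_{j,n_j}$. By \cite{JS81}, Cor.\ 2.5, $|\chi_{j,a}|=|\cdot|^{e_{j,a}}$, with $|e_{j,a}|<\frac12$. Hence the component of $I(\Pi,s)$ at $v$ is
\begin{equation}\label{3.2}
\mathop{\times}_{j=1}^{p}\ \mathop{\times}_{a=1}^{n_j}\ \langle\Delta_{j,a}\rangle,
\end{equation}
where $\Delta_{j,a}$ has length $m_j$, and its center has real exponent $\Re(s_j)+e_{j,a}$. Suppose that $\Delta_{j,a}$ precedes $\Delta_{j',a'}$. Then the second exponent exceeds the first by at least $1$. This forces $\Re(s_{j'})>\Re(s_j)$, and so $j'<j$. Thus \eqref{3.2} is ordered as in (a). Every nonzero submodule of \eqref{3.2} therefore contains $\langle\fm\rangle$, where $\fm=\{\Delta_{j,a}\}$ and $d(\fm)=\max_jm_j$.

Since $\Gamma$ is finite, \eqref{3.1} is isomorphic to a submodule of $I(\Pi,s)\otimes\CS$. By the filtration on $\CS$, any nonzero $G(F_v)$-submodule of it has a nonzero map to \eqref{3.2}, and hence has $\langle\fm\rangle$ as a subquotient. We conclude that \eqref{3.1} contains no nonzero small element when $\max_jm_j<m$.

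The image of $\varphi$ in $\CA^i/\CA^{i+1}$ thus lies in the summands with $\max_jm_j\geq m$. By Theorem \ref{thm 3.1}, it is represented by a sum $\varphi'\in\CA^i\cap\CE_m$ of main values attached to these summands. The irreducible subquotients of the $G(F_v)$-module generated by such a main value are subquotients of \eqref{3.2}; see the proof of Prop.\ 2 in \cite{La79}. By (b), $\varphi'$ is small. Then $\varphi-\varphi'$ is a small element of $\CA^{i+1}$, and it lies in $\CE_m$ by induction.
\end{proof}

\section{A descent operation on the product of two automorphic forms}

The goal of this section is the following vanishing of periods.

\begin{thm}\label{thm 4.1}
Let $\varphi_0$ be a cusp form, and let $\varphi_1\in\pi_1$. Let $W\subset F^n$ be a subspace with $\rk(\pi_1)<\dim W<n$. Then, for all $g\in G(\BA)$,
$$
\int_{[S_W]}\varphi_0(xg)\varphi_1(xg)\,dx=0.
$$
\end{thm}

\subsection{The coefficients which occur in the descent} Consider a decomposition into nonzero subspaces
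\begin{equation}\label{4.1}
F^n=E_0\oplus E_1\oplus\cdots\oplus E_{p-1}\oplus W,\qquad p\geq1,
\end{equation}
together with injective maps $y_i:E_i\rightarrow E_{i-1}$, $1\leq i\leq p-1$. We extend linear maps between the summands by zero, and put $X=y_1+\cdots+y_{p-1}$. Let
$$
N=1+\bigoplus_{0\leq i<j\leq p-1}\Hom(E_i,E_j)\oplus\bigoplus_{0\leq i\leq p-2}\Hom(E_i,W),
$$
$$
U=1+\Hom(E_{p-1},W),\qquad H=\SL(W)U.
$$
The group $N$ is the unipotent radical of a parabolic subgroup, and $\psi_X$ is a character of $[N]$. The group $H$ normalizes $N$. It commutes with $X$, because $X(x-1)=(x-1)X=0$ for $x\in H$. Put
$$
\varphi^X(g)=\int_{[N]}\varphi(ug)\psi_X^{-1}(u)\,du.
$$
For $p=1$, we have $N=1$ and $H=S_W$. Hence Theorem \ref{thm 4.1} is the case $p=1$ of the next proposition.

\begin{prop}\label{prop 4.2}
Assume that $n-\dim E_0>\rk(\pi_1)$. Then, for all $g\in G(\BA)$,
\begin{equation}\label{4.2}
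\int_{[H]}\varphi_0^X(xg)\,\varphi_1^{-X}(xg)\,dx=0.
\end{equation}
\end{prop}

\subsection{Proof of Proposition \ref{prop 4.2}} We use induction on $\dim W$. For $y\in\Hom(W,E_{p-1})$, $\psi_{X+y}$ is a character of $[UN]$ which extends $\psi_X$. Denote the corresponding coefficient by $\varphi^{X+y}$. Expanding both factors along $U$, we find that the left-hand side of \eqref{4.2} equals
\begin{equation}\label{4.3}
\int_{[\SL(W)]}\ \sum_{y\in\Hom(W,E_{p-1})}\varphi_0^{X+y}(ag)\,\varphi_1^{-X-y}(ag)\,da.
\end{equation}

Let us check that this converges absolutely. Take $a$ in a Siegel set of $\SL(W)(\BA)$. By the inequalities of Cauchy--Schwarz and Bessel, the sum of the absolute values is at most
$$
\sup_u|\varphi_0(uag)|\cdot\sup_u|\varphi_1(uag)|,
$$
where $u$ runs over a compact set of representatives of $[UN]$. The second factor is bounded by a power of $\|a\|$. There is a nonzero $w\in W$ such that $a^{-1}w$ has adelic height $O(\|a\|^{-\epsilon})$, for a fixed $\epsilon>0$. Since $u$ fixes $w$, the same bound holds for $(uag)^{-1}w$, uniformly in $u$. By the rapid decay of cusp forms, the first factor is bounded by every negative power of $\|a\|$. This proves the convergence of \eqref{4.3}, and also of \eqref{4.2}.

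There are three kinds of terms in \eqref{4.3}.

Suppose that $y=0$. The group $UN$ contains $1+\Hom(F^n/W,W)$, which is the unipotent radical of a proper parabolic subgroup, and $\psi_X$ is trivial on it. Since $\varphi_0$ is cuspidal, the term is zero.

Suppose that $y$ is injective. Let $h(t)$ act on $E_i$ by $t^{2i}$, and on $W$ by $t^{2p}$. Then $UN=N_h$, and $\varphi_1^{-X-y}=\CF_{h,-X-y}(\varphi_1)$. The matrix $X+y$ has rank
$$
\dim E_1+\cdots+\dim E_{p-1}+\dim W=n-\dim E_0>\rk(\pi_1).
$$
So its orbit is not bounded by $\CO(\pi_1)$, and the term is zero by Theorem \ref{thm 2.1}. These two cases settle the proposition when $\dim W=1$.

In the remaining case, $W'=\ker y$ is a nonzero proper subspace of $W$. Write $W=E_p\oplus W'$, and let $y_p$ be the restriction of $y$ to $E_p$. This gives data of the form \eqref{4.1}, with the same $E_0$, and with $p+1$, $W'$, $X+y$ in place of $p$, $W$, $X$. The new group $N$ is $UN$. The new group $H$ is
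$$
H'=\SL(W')\,(1+\Hom(E_p,W')),
$$
which is exactly the stabilizer of $y$ in $\SL(W)$. The contribution to \eqref{4.3} of the orbit of $y$ under $\SL(W)(F)$ is therefore
$$
\int_{H'(\BA)\backslash\SL(W)(\BA)}\ \int_{[H']}\varphi_0^{X+y}(xag)\,\varphi_1^{-X-y}(xag)\,dx\,da.
$$
The inner integral is zero by induction. This proves the proposition. \qed

\section{The integral is zero when $\sum\rk(\pi_i)<n$}

We now prove that (1) implies (3) in Theorem \ref{thm A}.

\begin{thm}\label{thm 5.1}
Assume that $\rk(\pi_1)+\cdots+\rk(\pi_l)<n$. Then \eqref{1.1} is zero, for every cusp form $\varphi_0$ and all $\varphi_i\in\pi_i$.
\end{thm}

\begin{proof}
Put $r_i=\rk(\pi_i)$, and arrange that $r_1$ is the largest. Then $1\leq r_i<\frac n2$, for $i\geq2$. By Theorem \ref{thm 3.2}, $\varphi_i\in\CE_{n-r_i}$. A Speh representation $\Delta(\tau,m)$ with $m>\frac n2$, on a block of $G$, is a character of $\GL_m(\BA)$. If $m=n$, this character is a residue of an Eisenstein series induced from characters of $\GL_{n-1}\times\GL_1$. Hence, for $i\geq2$, $\varphi_i$ is a sum of Taylor coefficients of functions $q(s)E(f,s)$, where the inducing data contain a character of $\GL_{d_i}(\BA)$, with $n-r_i\leq d_i\leq n-1$.

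We use three standard properties of these series; see \cite{MW95}, II.1.5, IV.1.9 and VI.2.1. First, $q(s)E(f,s)$ has moderate growth, locally uniformly in $s$. So its integral against a rapidly decreasing function is holomorphic and can be differentiated under the integral sign. Second, by the functional equations, we may assume that the block $\GL_{d_i}$ comes first. Third, in the domain of convergence, the sum of the absolute values of the terms has moderate growth. By analytic continuation in each factor, it now suffices to prove that
\begin{equation}\label{5.1}
\int_{G(F)\backslash G(\BA)^1}\varphi_0(g)\varphi_1(g)E_2(g)\cdots E_l(g)\,dg=0,
\end{equation}
where each $E_i$ is an absolutely convergent series of this kind.

The section defining $E_i$ is left invariant under the adele points of $S_{W}$, where $W$ is spanned by the first $d_i$ basis vectors. Collecting the terms of the series, we get
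$$
E_i(g)=\sum_{\dim W_i=d_i}f_{i,W_i}(g).
$$
Here $W_i$ runs over subspaces of $F^n$, the function $f_{i,W_i}$ is left invariant under $S_{W_i}(\BA)$, and $f_{i,\gamma W_i}(\gamma g)=f_{i,W_i}(g)$ for $\gamma\in G(F)$. Thus
$$
E_2\cdots E_l=\sum_W f_W,\qquad f_W=\sum_{W_2\cap\cdots\cap W_l=W}f_{2,W_2}\cdots f_{l,W_l}.
$$
The function $f_W$ is left invariant under $S_W(\BA)$, because $S_W\subset S_{W_i}$ for each $i$. Every subspace $W$ which occurs satisfies
$$
r_1<n-(r_2+\cdots+r_l)\leq\dim W\leq n-1.
$$
Choose one $W$ in each dimension, and let $Q_W$ be its stabilizer in $G$. By absolute convergence, \eqref{5.1} is the sum, over these $W$, of
$$
\int_{Q_W(F)S_W(\BA)\backslash G(\BA)^1}f_W(g)\int_{[S_W]}\varphi_0(xg)\varphi_1(xg)\,dx\,dg.
$$
The inner integral is zero by Theorem \ref{thm 4.1}.
\end{proof}

\begin{rmk}\label{rmk 5.2}
In this proof, and in those of Prop.\ \ref{prop 2.3} and Theorem \ref{thm 3.2}, the irreducibility of $\pi_i$ is needed only in a weak form. It is enough that $\pi_i$ has a central character and is a sum of copies of one irreducible unramified representation of $G(F_v)$, at a finite place $v$ where its cuspidal support is unramified. By (c), this holds for the space of Eisenstein series $E(\cdot,s)$ induced from an automorphic representation of a Levi subgroup, when $s$ is in general position. The orbit is then independent of $s$, and it is the orbit attached to the series. So Theorem \ref{thm 5.1} applies to such a factor for $s$ in general position, and by continuation for all $s$. The same is true of Theorem \ref{thm B}, whose proof uses only Theorem \ref{thm 5.1}. This is the form in which Ginzburg stated his conjecture.
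\end{rmk}

\section{Cuspidal products when $\sum\rk(\pi_i)\geq n$}

In this section, we complete the proof of Theorem \ref{thm A}. A smooth cuspidal function of uniform moderate growth, with a central character, is rapidly decreasing modulo the center (\cite{MW95}, I.2.12). If it is nonzero, it pairs nontrivially with some cusp form. So (2) implies (1), and it remains to show that (3) implies (2). We do this in three steps.

\subsection{Colorings of a cycle} Consider the cycle with vertices $\BZ/n\BZ$, and call $j$ the edge from $j$ to $j+1$. A proper subset $J$ of the edges divides the vertices into $n-|J|$ paths. Let $\mu(J)$ be the partition of $n$ given by the numbers of vertices in these paths. Call $J$ \emph{balanced} if the parts of $\mu(J)$ differ by at most one. In this case, $\mu(J)\leq\lambda$ for every partition $\lambda$ of $n$ with at most $n-|J|$ parts. A set of pairwise nonadjacent edges is balanced.

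\begin{lem}\label{lem 6.1}
Let $n-1\geq a_1\geq\cdots\geq a_l\geq0$ be integers with sum $n$. Then the edges can be divided into balanced sets $J_1,\dots,J_l$, with $|J_i|=a_i$.
\end{lem}

\begin{proof}
Suppose that $a_1\geq\frac n2$. Choose any balanced $J_1$ with $a_1$ edges. Each of its paths has at least two vertices, so the remaining edges are pairwise nonadjacent. They may be distributed arbitrarily among $J_2,\dots,J_l$.

Suppose that $a_1\leq\lfloor\frac{n-1}2\rfloor$. List the edges $1,\dots,n$ in the order $1,3,5,\dots,2,4,6,\dots$. Adjacent edges are at least $\lfloor\frac{n-1}2\rfloor$ places apart in this list. Take for $J_1,\dots,J_l$ consecutive blocks of the list.
\end{proof}

\subsection{Degenerate characters of the pro-$p$ Iwahori subgroup} Let $v$ be a finite place, with ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field $\BF_q$. Let $I\subset G(\mathfrak o)$ be the standard Iwahori subgroup, and let $I^+$ be the subgroup of matrices which are unipotent modulo $\varpi$. For $k\in I^+$, let $k_j\in\BF_q$ be the reduction of $k_{j,j+1}$ if $j<n$, and of $\varpi^{-1}k_{n,1}$ if $j=n$. Fix a nontrivial character $\theta$ of $\BF_q$. For a set of edges $J$,
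$$
\chi_J(k)=\theta\Big(\sum_{j\in J}k_j\Big)
$$
is a character of $I^+$.

\begin{lem}\label{lem 6.2}
Let $\langle\fm\rangle$ be an unramified representation of $G(F_v)$, and let $J$ be a proper set of edges with $\mu(J)\leq\lambda(\fm)$. Then $\langle\fm\rangle$ contains a nonzero vector on which $I^+$ acts by $\chi_J$.
\end{lem}

\begin{proof}
The matrix $\left(\begin{smallmatrix}&I_{n-1}\\ \varpi&\end{smallmatrix}\right)$ normalizes $I^+$ and rotates the coordinates $k_j$. So we may assume that $n\notin J$. Then $\chi_J$ is inflated from the upper unipotent subgroup $N$ of $G(\BF_q)$. Let $b_1,\dots,b_t$ be the lengths of the segments of $\fm$, and let $P\subset G(\BF_q)$ be the standard parabolic subgroup of this type. By (c), the restriction of $\langle\fm\rangle$ to $G(\mathfrak o)$ contains the space of functions on $P\backslash G(\BF_q)$. It suffices to find a permutation matrix $w$ such that $\chi_J$ is trivial on $N\cap w^{-1}Pw$. Indeed, the function $pwu\mapsto\chi_J(u)$, extended by zero, is then the required vector.

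The cosets $Pw$ correspond to the maps $c:\{1,\dots,n\}\rightarrow\{1,\dots,t\}$ whose fibers have sizes $b_1,\dots,b_t$. The root subgroup $(j,j+1)$ lies in $w^{-1}Pw$ if and only if $c(j)\leq c(j+1)$. So we need $c$ to be strictly decreasing along each path of $J$. To give such a $c$ is to give a matrix of zeros and ones whose row sums are the parts of $\mu(J)$ and whose column sums are the $b_i$. By the Gale--Ryser theorem \cite{Ry57}, such a matrix exists, since $\mu(J)\leq\lambda(\fm)$.
\end{proof}

\subsection{Proof that the product is cuspidal, for certain vectors} Assume (3). Choose integers $0\leq a_i\leq\rk(\pi_i)$ with sum $n$, and let $J_1,\dots,J_l$ be as in Lemma \ref{lem 6.1}, after renumbering. The partition $\CO(\pi_i)$ has $n-\rk(\pi_i)\leq n-a_i$ parts. Hence $\mu(J_i)\leq\CO(\pi_i)$. Let $v$ be a finite place at which all the $\pi_i$ are unramified. By Prop.\ \ref{prop 2.3} and Lemma \ref{lem 6.2}, the space $\pi_i'\subset\pi_i$ on which $I^+$ acts by $\chi_{J_i}$ is nonzero.

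There is $\varphi_i\in\pi_i'$ with $\varphi_i(1)\neq0$. Otherwise, since $\pi_i'$ is stable under the action at all the places other than $v$, and automorphic forms are real analytic, its elements would vanish on $G(\BA^v)$. They would then be zero, by the density of $G(F)G(\BA^v)$. Thus $\Phi=\varphi_1\cdots\varphi_l$ is nonzero. Since the $J_i$ partition the set of edges,
$$
\Phi(gk)=\theta(k_1+\cdots+k_n)\,\Phi(g),\qquad k\in I^+.
$$

Let $Q$ be a standard maximal parabolic subgroup, with unipotent radical $U$, and let $\Phi_U$ be the constant term. Let $g\in G(\BA)$, and write $g_v=xwk$, with $x\in Q(F_v)$, $w$ a permutation matrix and $k\in I$. The group $w^{-1}Uw$ consists of the root subgroups $(i,j)$ with $i\in T$ and $j\notin T$, for a nonempty proper subset $T\subset\BZ/n\BZ$. There is $j\in T$ with $j+1\notin T$. So the character $\theta(k_1+\cdots+k_n)$ is nontrivial on $I^+\cap w^{-1}U(F_v)w$. Conjugation by $I$ only multiplies each coordinate $k_j$ by a unit. Hence the character is also nontrivial on $I^+\cap g_v^{-1}U(F_v)g_v$. On the other hand, $\Phi_U(gk')=\Phi_U(g)$ for every $k'$ in this group. It follows that $\Phi_U(g)=0$. Thus $\Phi$ is cuspidal, and Theorem \ref{thm A} is proved.

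\section{The dimension equation}

We deduce Theorems \ref{thm B} and \ref{thm C}. Once the inequality (3) is known, the computation is essentially the one in \cite{Si92}.

Let $b=(b_1\geq b_2\geq\cdots)$ be the transpose of a partition $\lambda$ of $n$. The orbit $\lambda$ has rank $r=n-b_1$, and its dimension is
$$
n^2-\sum_jb_j^2=nr+\delta(b),\qquad\text{where}\quad\delta(b)=\sum_{j\geq2}b_j(b_1-b_j)\geq0.
$$
Since $b_j\leq r$ for $j\geq2$, we have
\begin{equation}\label{7.1}
\delta(b)\geq r(n-2r),
\end{equation}
with equality only if $b$ has at most two parts. In particular, $\delta(b)\geq n-2r$ whenever $r\geq1$. Let $r_i,\delta_i$ be these numbers for $\CO(\pi_i)$. A cuspidal representation is generic, so $\dim\pi_0=\frac12n(n-1)$. Therefore
\begin{equation}\label{7.2}
2\Big(\sum_{i=0}^l\dim\pi_i-(n^2-1)\Big)=n\Big(\sum_{i=1}^lr_i-n\Big)+\sum_{i=1}^l\delta_i-(n-2).
\end{equation}
Assume that \eqref{1.1} is not identically zero. By Theorem \ref{thm 5.1}, $\sum r_i\geq n$. If $\sum r_i>n$, then \eqref{7.2} is at least $2$. So, in both theorems, we may assume that $\sum r_i=n$.

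\begin{proof}[Proof of Theorem \ref{thm B}]
We have $\sum\delta_i\geq\sum(n-2r_i)=(l-2)n\geq n$. Hence \eqref{7.2} is at least $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
Let $b,c$ be the transposes of the two orbits, labeled so that $b_1\geq c_1$. Since $r_1+r_2=n$, we have $b_1=n-r$ and $c_1=r$, with $1\leq r\leq\frac n2$. We must compare $\delta(b)+\delta(c)$ with $n-2$.

If $r=1$, then $b=(n-1,1)$ and $c=(1^n)$. The sum is $n-2$, and this is case (1). From now on, let $r\geq2$.

Suppose that $n\geq2r+2$. By \eqref{7.1},
$$
\delta(b)\geq n-2+(r-1)(n-2r-2)\geq n-2.
$$
The sum equals $n-2$ only if $n=2r+2$, $b=(r+2,r)$ and $\delta(c)=0$. The last condition means that all the parts of $c$ equal $r$. Then $r$ divides $2r+2$, so $r=2$. We get $b=(4,2)$ and $c=(2,2,2)$, which is case (4).

Suppose that $n=2r+1$. Then $\delta(b)\geq r$, with equality only for $b=(r+1,r)$. Also,
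$$
\delta(c)=r(r+1)-\sum_{j\geq2}c_j^2\geq r-1,
$$
with equality only for $c=(r,r,1)$. So the sum is at least $n-2$, with equality exactly in case (3).

Suppose that $n=2r$. Then $\delta(b)=r^2-\sum_{j\geq2}b_j^2$. This is zero for $b=(r,r)$, it equals $n-2$ for $b=(r,r-1,1)$, and it is larger for every other $b$. The same holds for $c$. So the sum is less than $n-2$ only when both orbits are $(2^r)$, and it equals $n-2$ exactly in case (2).

Finally, the ranks add up to $n$ in each of the four cases. The last assertion therefore follows from Theorem \ref{thm A}.
\end{proof}

\end{document}
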